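\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theoremn}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\def\CC{\mathbf{C}}\def\FF{\mathbf{F}}\def\QQ{\mathbf{Q}}\def\ZZ{\mathbf{Z}}
\def\Ww{\mathcal{W}}\def\Pp{\mathcal{P}}\def\Aa{\mathcal{A}}\def\Rr{\mathcal{R}}
\def\oo{\mathfrak{o}}\def\pp{\mathfrak{p}}\def\cc{\mathfrak{c}}\def\fa{\mathfrak{a}}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\si{\sigma}
\def\ep{\varepsilon}\def\vs{\varsigma}\def\vphi{\varphi}
\def\bg{\boldsymbol{\gamma}}\def\bc{\mathbf{c}}\def\one{\mathbf{1}}
\def\tG{\widetilde{\Gamma}}
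\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\rsw}{rsw}\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\As}{As}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Nm}{N}

\begin{document}

\title{On $L$-packets of arbitrary depth and the residue field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By classifying the irreducible representations of the wild inertia group of a nonarchimedean local field in terms of finite sequences of leading terms, we show that the local factors of pairs of representations of its Weil group depend only on the residue field, up to roots of unity of $p$-power order. There is no restriction on the dimension, the depth or the characteristic. For any two $p$-adic fields with the same residue field of odd characteristic, we deduce a bijection between the irreducible representations of corresponding classical groups which preserves $L$-packets, reducibility points, formal degrees and Gan--Gross--Prasad multiplicities.
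\end{abstract}

\maketitle

\section{Introduction}

The local Langlands correspondence is now a theorem for general linear groups~\cite{LRS,HT,H00} and, over $p$-adic fields, for classical groups~\cite{Arthur,Mok,KMSW,AGIKMS,HD}. It converts basic questions of harmonic analysis into questions about the local factors of tensor products of representations of the Weil group. This is so for the reducibility of parabolic induction, for formal degrees, and for restriction to a smaller classical group. To obtain answers, one then needs a description of the representations from which these factors can be read off.

In depth zero such a description is available. Lust and Stevens~\cite{LS} compute the reducibility points of a depth zero cuspidal representation of a classical group, and hence its $L$-packet, up to a small ambiguity. Their answer is given by polynomials over the residue field, and the local field itself does not appear in it.

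In positive depth, the corresponding results~\cite{BHS,KSS} are expressed through simple characters. These are built from extensions which may be wildly ramified, and they involve the local field to a precision which grows with the depth. The comparison theorems of Deligne and Kazhdan~\cite{De84,Kaz} (see~\cite{GV} for classical groups) have the same feature: they hold up to a given depth, for fields which are sufficiently close, and do not compare $\QQ_p$ with $\FF_p((t))$ from depth one onwards. When $p$ is large compared with the rank, Howe's factorizations~\cite{Howe} reduce matters to characters of tamely ramified extensions. For small $p$ there is no such reduction.

We prove here that the local field can nevertheless be removed from the answers in every depth, for all $p$ in the case of general linear groups and for all odd $p$ in the case of classical groups.

\medskip

We now give the statements. Let $F$ and $F'$ be nonarchimedean local fields, of any characteristics, with the same residue field $k$ of characteristic $p$. A choice of uniformizers identifies the tame quotients of the Weil groups $\Ww_F$ and $\Ww_{F'}$. It therefore matches the tamely ramified extensions $K/F$ and $K'/F'$, and their tame representations. We use the additive characters $\psi_K,\psi_{K'}$ fixed in Section~\ref{S.notation}.

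\begin{theoremn}\label{thm:A}
For each finite tamely ramified extension $K/F$, there is an equivalence $\si\mapsto\si'$ from the category of finite-dimensional smooth complex representations of $\Ww_K$ to that of $\Ww_{K'}$, with the following properties.
\begin{enumerate}
\item The equivalences preserve dimension and depth, and are the identity on tame representations. They commute with tame induction and restriction, and with tensoring by tame representations.
\item For all $\si,\tau$, there is a root of unity $\zeta$ of $p$-power order such that
\begin{align*}
L(s,\si^\vee\otimes\tau)&=L(s,\si'^\vee\otimes\tau'),\\
\ep(s,\si^\vee\otimes\tau,\psi_K)&=\zeta\,\ep(s,\si'^\vee\otimes\tau',\psi_{K'}).
\end{align*}
\item If $p$ is odd, they commute with duality and preserve orthogonal, symplectic, conjugate-orthogonal and conjugate-symplectic representations. They also preserve the $L$-factors and conductors of symmetric squares, exterior squares and Asai representations.
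\end{enumerate}
\end{theoremn}

Through the Langlands correspondence, this matches the irreducible representations of the groups $\GL_n(F)$ and $\GL_n(F')$, for all $n$ at once, compatibly with Rankin--Selberg factors. The root of unity $\zeta$ cannot be removed (Remark~\ref{rmk:sharp}). However, the root numbers which govern classical groups are signs, so for odd $p$ they are preserved exactly.

\begin{theoremn}\label{thm:B}
Suppose that $F,F'$ have characteristic zero and that $p$ is odd. Let $G$ be a symplectic, special orthogonal or unitary group over $F$, not necessarily quasi-split, and let $G'$ be the corresponding group over $F'$. There are bijections $\pi\mapsto\pi'$ between the irreducible representations of $G$ and of $G'$ which, as $G$ varies, preserve:
\begin{enumerate}
\item $L$-packets, and tempered, discrete series and cuspidal representations;
\item formal degrees, Plancherel measures and cuspidal reducibility points;
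\item the Gan--Gross--Prasad multiplicities, for Bessel models, of representations in generic $L$-packets.
\end{enumerate}
\end{theoremn}

As usual, representations of an even special orthogonal group are taken here up to conjugacy by the full orthogonal group.

Both theorems come from explicit formulae. In Theorem~\ref{thm:codes}, we parametrize the irreducible representations of the wild inertia group by \emph{codes}: these are finite sequences of monomials $u\varpi^{-r}$, with $u\in\bar k^\times$ and $r\in\QQ$, subject to some inequalities. The dimension of a representation is read off from the denominators in its code. The local constant of a pair of distinct representations is a quadratic Gauss sum, attached to the first place at which the two codes differ (Theorem~\ref{thm:eps}).

The parametrization depends on choices, so the bijections above are not canonical, and we do not give a rule for computing a code from a cuspidal type. Nor do we treat classical groups when $p=2$, where Theorem~\ref{thm:B} is false.

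The argument builds on the ultrametrics of Heiermann~\cite{Hei} and Bushnell--Henniart~\cite{BH17}, which describe conductors of pairs. In Section~\ref{S.pairs} we refine the conductor of a pair to a leading term, which turns out to be additive. In Sections~\ref{S.dim}--\ref{S.codes} we combine this with the conductor formula of~\cite{BHK} to obtain the classification. Its shape is that of MacLane's inductive valuations~\cite{ML}; polynomial parameters were used for representations of division algebras by Zink~\cite{Zink}. The local constants are computed in Section~\ref{S.eps}. There we use results of Deligne and Henniart~\cite{De76,DH} and a method of Paskunas--Stevens~\cite{PS}; the case in which one member of the pair is tame is due to Henniart~\cite{H84}. The two theorems are deduced in Sections~\ref{S.synthesis} and~\ref{S.packets}, the second of which ends with an example.

\section{Notation and background}\label{S.notation}

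We fix a separable closure $\bar F$ of $F$, with valuation $v$ such that $v(F^\times)=\ZZ$. For a finite extension $L/F$ in $\bar F$, we have the ring of integers $\oo_L$, its maximal ideal $\pp_L$, the group $U_L^1=1+\pp_L$ and the Weil group $\Ww_L$. For $x\ge0$, we write $\Ww_L^x$ for the ramification subgroup in the upper numbering and $\Ww_L^{x+}$ for the closure of $\bigcup_{y>x}\Ww_L^y$; we omit the subscript when $L=F$. Thus $\Pp=\Ww^{0+}$ is the wild inertia group.

A \emph{tame field} is a finite tamely ramified extension $E/F$; we put $\Gamma_E=\Ww_E/\Pp$ and $\Gamma=\Gamma_F$. An extension is \emph{totally wild} if it is totally ramified of $p$-power degree. Representations of Weil groups are smooth, complex and (except in Lemma~\ref{lem:bundle}) finite-dimensional. One is \emph{tame} if it is trivial on wild inertia, and \emph{wild} if it has no non-zero vector fixed by wild inertia. For $x\in\QQ$, we write $\den(x)$ for the $p$-part of the denominator of $x$.

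\subsection{Leading terms}
Let $R$ be the quotient of $\bar F^\times$ by the group of $y$ with $v(y-1)>0$, and put $|c|=-v(c)$ for $c\in R$. The group $R$ contains every $L^\times/U_L^1$. It is uniquely $p$-divisible, and $\Ww_F$ acts on it through $\Gamma$. For $r\in\QQ$, the elements with $|c|=r$ are the non-zero vectors of the $\bar k$-line
\[
R_r=\{y: v(y)\ge -r\}/\{y: v(y)>-r\}.
\]
A compatible system of roots in $R$ of a uniformizer $\varpi$ gives $R=\bar k^\times\times\varpi^{\QQ}$. With this choice, the group $\Gamma$ and its action on $R$ are described in terms of $k$ alone.

\subsection{Local constants}
We fix a character $\psi$ of $F$ whose restriction to $\oo_F$ is $x\mapsto\exp(2\pi i\tr_{k/\FF_p}(\bar x)/p)$, and put $\psi_L=\psi\circ\tr_{L/F}$. For a tame field $E$, the character $\psi_E$ is trivial on $\pp_E$ and induces a non-trivial character of the residue field, invariant under $x\mapsto x^p$. For a representation $V$ of $\Ww_L$ we abbreviate $\ep(V)=\ep(\frac12,V,\psi_L)$. For an extension $M/L$ we have
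\[
\ep(\Ind_{M/L}V)=\lambda_{M/L}^{\dim V}\ep(V),\qquad\text{where }\lambda_{M/L}=\ep(\Ind_{M/L}\one).
\]
For $a,b\in\CC^\times$, we write $a\equiv b$ if $a/b$ is a root of unity of $p$-power order. Note that $a^p\equiv b^p$ implies $a\equiv b$.

For $p$ odd and $c\in L^\times$, let $g_L(c)$ be the Weil index of $x\mapsto\psi_L(cx^2/2)$. It depends only on the square class of $c$ and, with $(\cdot,\cdot)$ the Hilbert symbol, it satisfies~\cite{Weil}
\begin{equation}\label{eq:weil}
g_L(c)^4=1,\qquad g_L(-c)=g_L(c)^{-1},\qquad g_L(1)g_L(ab)=(a,b)g_L(a)g_L(b).
\end{equation}
For $p=2$ we put $g_L=1$.

Let $\chi$ be a wild character of $L^\times$, and let $n$ be maximal such that $\chi$ is non-trivial on $1+\pp_L^n$. We define $c(\chi)\in L^\times/U^1_L$ by $\chi(1+y)=\psi_L(c(\chi)y)$, for $y\in\pp_L^n$. The classical evaluation of the Gauss sum (see~\cite{H84}) gives
\begin{equation}\label{eq:char}
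\ep(\chi)\equiv\chi(c(\chi))^{-1}g_L(c(\chi)).
\end{equation}

\subsection{Refined conductors}
Let $x>0$. The group $\Ww_L^x/\Ww_L^{x+}$ is centralized by wild inertia, and is trivial unless $x$ is rational. Given a non-trivial character $\chi$ of it, choose a finite extension $M/L$, fixed by $\Ww_L^x$, such that $\chi$ extends to a character $\chi_M$ of $\Ww_M$. The \emph{refined Swan conductor} of $\chi$ is $\rsw(\chi)=c(\chi_M)\in R$; we also put $\rsw(\one)=0$.

Beyond the ramification breaks of an extension, the norm is given to first order by the trace~\cite[Chapter~V]{Serre}, so $\rsw(\chi)$ is independent of the choices. It is then clear that $\rsw$ is additive, injective and Galois equivariant. When $L=F$, the expression for the different in terms of the Herbrand function gives $|\rsw(\chi)|=x$. Since every element of $R$ has a representative fixed by $\Ww^x$, we obtain an isomorphism
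\begin{equation}\label{eq:rsw}
\rsw:\Hom(\Ww^x/\Ww^{x+},\CC^\times)\xrightarrow{\ \sim\ }R_x,\qquad\text{for }x\in\QQ_{>0}.
\end{equation}

For a representation $V$ of the wild inertia group of $L$, we define $\cc(V)\in R$ to be the product of the $\rsw(\chi)$, over all $x>0$ and all non-trivial characters $\chi$ of $\Ww_L^x$ in $V^{\Ww_L^{x+}}$, counted with multiplicity. For a representation of $\Pp$, this is the same over every tame field, and
\[
|\cc(V)|=\Sw(V)=\int_0^\infty\bigl(\dim V-\dim V^{\Ww^x}\bigr)\,dx .
\]
The following is due to Deligne and Henniart~\cite[\S4]{DH}. We include the proof in order to identify the element which occurs.

\begin{lemma}\label{lem:DH}
Let $V,U$ be representations of $\Ww_L$. Suppose that, for some $x>0$, the group $\Ww_L^x$ acts trivially on $U$ and has no non-zero fixed vector in $V$. Then $\cc(V)\in L^\times/U_L^1$ and
\[
\ep(V\otimes U)\equiv\det U(\cc(V))^{-1}\ep(V)^{\dim U}.
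\]
\end{lemma}

\begin{proof}
We may suppose that $V$ is irreducible and that $x$ is its break. Then $V$ is induced from a representation on which $\Ww_L^x$ acts by a character. By Brauer's theorem, it is an integral combination of representations $\Ind_{M/L}\chi$, with $M$ fixed by $\Ww_L^x$, and $\chi$ trivial on $\Ww_L^{x+}$ but not on $\Ww_L^x$. By definition, $\cc(\Ind_{M/L}\chi)=\Nm_{M/L}c(\chi)$. This proves the first assertion, and reduces the second to the case of a character $V=\chi$.

Again by Brauer's theorem, $U-(\dim U)\one$ is an integral combination of virtual representations $\Ind_{M/L}(\omega-\one)$, with $M$ fixed by $\Ww_L^x$ and $\omega$ a character trivial on $\Ww_L^x$. The characters $\chi|_{\Ww_M}$ and $\omega\chi|_{\Ww_M}$ both have invariant $c(\chi)$. By~\eqref{eq:char}, the local constant of $\chi\otimes\Ind_{M/L}(\omega-\one)$ is therefore $\equiv\omega(c(\chi))^{-1}$. Since $\Ind_{M/L}(\omega-\one)$ has determinant $\omega|_{L^\times}$, the result follows.
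\end{proof}

In particular, for wild $V$, the element $\cc(V)$ is determined by the local constants of the twists of $V$ by tame characters. It follows that $\cc(\Ind_{M/L}V)=\Nm_{M/L}\cc(V)$, for any wild representation $V$ of $\Ww_M$.

\section{Leading terms of pairs}\label{S.pairs}

Let $X$ be the set of equivalence classes of irreducible representations of $\Pp$. Each $\al\in X$ has $p$-power dimension. Its stabilizer in $\Gamma$ is $\Gamma_E$, for some tame field $E$, and $\al$ extends to $\Ww_E$~\cite[\S1]{BH14}. By Lemma~\ref{lem:DH}, if $\Gamma_E$ fixes both $\al$ and $\be$ then
\begin{equation}\label{eq:HA}
\cc(\al^\vee\otimes\be)\in E^\times/U_E^1,\qquad\text{so that}\qquad e(E/F)\Sw(\al^\vee\otimes\be)\in\ZZ .
\end{equation}
We put $\tG=\Gamma\times\{\pm1\}$ if $p$ is odd, and $\tG=\Gamma$ if $p=2$. Here $-1$ acts on $X$ by duality, and on $R$ by $c\mapsto-c$.

For $\al,\be\in X$, we define
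\[
\vs(\al,\be)=\frac{\Sw(\al^\vee\otimes\be)}{\dim\al\dim\be}
\qquad\text{and, if }\al\ne\be,\qquad
c(\al,\be)=\cc(\al^\vee\otimes\be)^{1/\dim\al\dim\be}.
\]
Thus $|c(\al,\be)|=\vs(\al,\be)$. For $r\ge\vs(\al,\al)$ we have the \emph{ball}
\[
B(\al,r)=\{\be\in X:\vs(\al,\be)\le r\}.
\]
If $r>\vs(\al,\al)$ is rational and $\be,\ga\in B(\al,r)$, we define $c_r(\be,\ga)\in R_r$ to be $c(\be,\ga)$ if $\be\neq\ga$ and $\vs(\be,\ga)=r$, and to be $0$ otherwise. Part~(i) of the next proposition is in~\cite{Hei,BH17}.

\begin{proposition}\label{prop:add}
\begin{enumerate}
\item We have $\vs(\al,\ga)\le\max\{\vs(\al,\be),\vs(\be,\ga)\}$, and $\vs(\al,\be)>\vs(\al,\al)$ if $\be\ne\al$.
\item For rational $r>\vs(\al,\al)$, the map $c_r(\al,\cdot):B(\al,r)\to R_r$ is surjective and
\[
c_r(\be,\ga)=c_r(\al,\ga)-c_r(\al,\be),\qquad\text{for }\be,\ga\in B(\al,r).
\]
\item For $h\in\tG$ and $\al\ne\be$, we have $c(h\al,h\be)=h\,c(\al,\be)$.
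\end{enumerate}
\end{proposition}

\begin{proof}
For a closed normal subgroup $H$ of $\Pp$, let $N_\al(H)$ be the sum of the squares of the dimensions of the distinct irreducible components of $\al|_H$; this is a power of $p$. By Clifford theory, if $\Hom_H(\al,\be)\ne0$ then $\al|_H$ and $\be|_H$ are proportional, and this space has dimension $\dim\al\dim\be/N_\al(H)$.

Let $\delta(\al,\be)$ be the least $x\ge0$ such that $\Hom_{\Ww^{x+}}(\al,\be)\ne0$. Then $\delta$ is an ultrametric on $X$ and $\vs(\al,\be)=\Sigma_\al(\delta(\al,\be))$, where
\[
\Sigma_\al(x)=x+\int_x^\infty\bigl(1-N_\al(\Ww^y)^{-1}\bigr)\,dy .
\]
The function $\Sigma_\al$ is strictly increasing and piecewise linear, with rational slopes and break points. It agrees with $\Sigma_\be$ for $x\ge\delta(\al,\be)$. This gives~(i).

In~(ii), write $r=\Sigma_\al(x)$, so that $x$ is rational and positive, and $B(\al,r)$ consists of the $\be$ which are proportional to $\al$ on $\Ww^{x+}$. We identify the characters of $\Ww^x/\Ww^{x+}$ with $R_x$ by~\eqref{eq:rsw}; they are fixed by $\Pp$. Let $A\subset R_x$ be the finite group of characters which fix $\al|_{\Ww^x}$ under twisting.

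For $\be,\ga\in B(\al,r)$, a character $\chi$ occurs in $\Hom_{\Ww^{x+}}(\be,\ga)$ if and only if $\be|_{\Ww^x}\otimes\chi$ is proportional to $\ga|_{\Ww^x}$. These characters therefore form a coset $t(\be,\ga)\in R_x/A$, and
\[
t(\be,\ga)=t(\al,\ga)-t(\al,\be).
\]
Each has multiplicity $\dim\be\dim\ga/N$, where $N=N_\al(\Ww^x)$. The coset is non-zero exactly when $\vs(\be,\ga)=r$. Moreover, $t(\al,\cdot)$ is surjective, because every irreducible representation of $\Ww^x$ occurs in one of $\Pp$.

The breaks greater than $x$ contribute to $\cc(\be^\vee\otimes\ga)$ a factor $\kappa^{\dim\be\dim\ga}$, where $\kappa\in R$ depends only on $\al|_{\Ww^{x+}}$. Hence
\[
c_r(\be,\ga)=\kappa\,\Bigl(\prod_{\chi\in t(\be,\ga)}\chi\Bigr)^{1/N},
\]
both sides being zero when $t(\be,\ga)=A$. Now $\prod_{a\in A}(T+a)$ is an additive polynomial with kernel $A$, and $N$ is a power of $p$. The right hand side is thus the image of $t(\be,\ga)$ under an isomorphism of groups $R_x/A\to R_r$, which proves~(ii).

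Finally, (iii) is clear for $h\in\Gamma$, while $c(\al^\vee,\be^\vee)=c(\be,\al)=-c(\al,\be)$ by~(ii).
\end{proof}

\section{Dimensions}\label{S.dim}

In this section we determine the least dimension of a representation with given leading term. We begin by recalling what we need from the theory of simple characters.

Let $E$ be a tame field. For a $\Gamma_E$-orbit $O$ in $X$, put $\deg O=\sum_{\al\in O}\dim\al$. For two orbits, let $\vs(O,O')$ be the mean value of $\vs$ on $O\times O'$. We set
\[
D_O(r)=\min\{\deg O':\vs(O,O')\le r\},\qquad\text{for }r\ge\vs(O,O).
\]

\begin{theorem}[\cite{BK,BHK,BH17}]\label{thm:BH}
\begin{enumerate}
\item The function $D_O$ is a right-continuous step function, and $\int_{\vs(O,O)}^SD_O(r)\,dr=S$ for all large $S$.
\item Suppose that $O=\{\al\}$, and that $D_O$ jumps at $r$, from the value $d^-$ on the left to $d=D_O(r)$. Then $d^-=d\den(dt)$, where $t=\int_{\vs(\al,\al)}^rD_O$.
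\end{enumerate}
\end{theorem}

These results are stated differently in the references, so we give the translation. The Langlands correspondence over $E$ induces a bijection $O\leftrightarrow\Theta$ between orbits and endo-classes, with $\deg O=\deg\Theta$; the orbits with one element correspond to the totally wild endo-classes~\cite[\S6]{BH14}. Realize $\Theta$ on a simple stratum $[\fa,n,0,b]$, with $\fa$ of period $e_\fa$. For $t\ge0$, let $d(t)=[E[b_t]:E]$, where $[\fa,n,\lfloor te_\fa\rfloor,b_t]$ is a simple stratum equivalent to $[\fa,n,\lfloor te_\fa\rfloor,b]$; we take $d(t)=1$ for $t\ge n/e_\fa$. Then $d(t)$ is the least degree of an endo-class $\Theta'$ with $\mathbb{A}(\Theta,\Theta')\le t$, where $\mathbb{A}$ is the ultrametric of~\cite{BH17}.

The conductor formula~\cite[6.5]{BHK}, in the form given in~\cite[\S\S4--5]{BH17}, says that
\[
e(E/F)\,\vs(O,O')=\Phi_\Theta(\mathbb{A}(\Theta,\Theta')),
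\]
where $\Phi_\Theta$ is continuous, has right derivative $1/d(t)$, and satisfies $\Phi_\Theta(t)=t$ for large $t$. Thus $D_O(\Phi_\Theta(t)/e(E/F))=d(t)$, and this gives~(i). At a jump $t$ of $d$, the derived stratum is equivalent to one defined by a minimal element over $E[b_t]$. The ramification index therefore changes by a factor equal to the denominator of $t\,e(E[b_t]/E)$~\cite[(2.2.8), (2.4.1)]{BK}. For totally wild $\Theta$, this is~(ii).

\medskip

For $\al\in X$, let $D_\al(r)$ be the least dimension of an element of $B(\al,r)$.

\begin{lemma}\label{lem:fixed}
\begin{enumerate}
\item If $\Gamma_E$ fixes $\al$, then $D_\al$ is the function attached to the $\Gamma_E$-orbit $\{\al\}$.
\item If a ball is stable under $\Gamma_E$, then one of its elements of least dimension is fixed by $\Gamma_E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Enlarging $E$ can only decrease the function $D_{\{\al\}}$. By Theorem~\ref{thm:BH}(i), its integral does not change, so the function is independent of $E$. For given $r$, its value is $D_\al(r)$ once $E$ is large enough.

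(ii) Let $r_0$ be the radius of the ball. Choose an orbit $O$ of least degree in it, take $\be\in O$, and put $m=\#O$ and $d=\dim\be$. For $r\ge r_0$, the ball $B(\be,r)$ is stable under $\Gamma_E$, so $\vs(O,O')\le r$ if and only if $O'\subseteq B(\be,r)$. It follows that $D_O\ge D_\be$ on $[r_0,\infty)$, and that $D_O=md$ on $[\vs(O,O),r_0]$. Also
\[
\vs(O,O)\le\tfrac1m\vs(\be,\be)+\bigl(1-\tfrac1m\bigr)r_0,
\]
whence
\[
\int_{\vs(O,O)}^{r_0}D_O\ \ge\ d\,(r_0-\vs(\be,\be))\ \ge\ \int_{\vs(\be,\be)}^{r_0}D_\be .
\]
By~(i) and Theorem~\ref{thm:BH}(i), the functions $D_O$ and $D_\be$ have the same integral up to any large $S$. They must therefore agree on $[r_0,\infty)$. In particular $md=D_\be(r_0)\le d$, as required.
\end{proof}

\begin{proposition}\label{prop:step}
Let $r>\vs(\al,\al)$ be rational, and suppose that $d=\dim\al$ is the least dimension in $B(\al,r)$. Let $c\in R_r$ be non-zero and put $Y=\{\be\ne\al:c(\al,\be)=c\}$.
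\begin{enumerate}
\item The least dimension in $Y$ is $d'=d\den(d^2r)$.
\item If $\be\in Y$ has dimension $d'$, then $d'(r-\vs(\be,\be))=d(r-\vs(\al,\al))$.
\item Some $\be\in Y$ of dimension $d'$ is fixed by the stabilizer $H$ of $(\al,c)$ in $\tG$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:add}, the set $Y$ is non-empty, and $Y=\{\ga:\vs(\be,\ga)<r\}$ for each $\be\in Y$. Take $\be\in Y$ of least dimension $d'$. Then $D_\be=d'$ on $[\vs(\be,\be),r)$ and $D_\al=d$ on $[\vs(\al,\al),r]$, while $D_\al=D_\be$ on $[r,\infty)$. By Theorem~\ref{thm:BH}(i),
\[
t:=d'(r-\vs(\be,\be))=d(r-\vs(\al,\al)).
\]
Thus $dt=d^2r-\Sw(\al^\vee\otimes\al)$, so $\den(dt)=\den(d^2r)$ by~\eqref{eq:HA}. If $d'>d$, then Theorem~\ref{thm:BH}(ii) gives $d'=d\den(d^2r)$. If $d'=d$, then $d^2r=\Sw(\al^\vee\otimes\be)$, so $\den(d^2r)=1$. This proves (i) and~(ii).

For~(iii), write $H\cap\Gamma=\Gamma_E$. The $\Gamma_E$-orbit of $\be$ is a finite subset of $Y$, so it lies in a ball $B(\be,r_0)$ with $r_0<r$. This ball is stable under $\Gamma_E$, so by Lemma~\ref{lem:fixed} we may suppose that $\Gamma_E$ fixes $\be$. This is enough unless $p$ is odd and there is some $h\in H\setminus\Gamma_E$ with $h\be\ne\be$.

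In that case, put $c_1=c(\be,h\be)$, so that $|c_1|<r$. Then $\Gamma_E$ fixes $c_1$, and $hc_1=c(h\be,\be)=-c_1$. By Proposition~\ref{prop:add}, the set
\[
Y_1=\{\ga\ne\be:c(\be,\ga)=c_1/2\}\subset Y
\]
is stable under $H$. By~(i), the least dimension in $Y_1$ is the same as in the set defined by $c_1$. The latter contains $h\be$, so this dimension is $d'$. By the previous paragraph, $Y_1$ contains some $\be_1$ of dimension $d'$ fixed by $\Gamma_E$, and then $\vs(\be_1,h\be_1)<\vs(\be,h\be)$. By~\eqref{eq:HA}, these numbers lie in $(e(E/F)d'^2)^{-1}\ZZ_{\ge0}$. After finitely many repetitions we thus reach an element fixed by $h$.
\end{proof}

\section{Representations of wild inertia}\label{S.codes}

Let $\bc=(c_1,\ldots,c_n)$ be a finite, possibly empty, sequence in $R$. We put $r_i=|c_i|$ and define numbers $d_i,\vs_i$ by $d_0=1$, $\vs_0=0$ and
\begin{equation}\label{eq:rec}
d_i=d_{i-1}\den(d_{i-1}^2r_i),\qquad d_i\vs_i=d_{i-1}\vs_{i-1}+(d_i-d_{i-1})r_i .
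\end{equation}
We call $\bc$ a \emph{code} if $\vs_{i-1}<r_i<r_{i-1}$ for $1\le i\le n$, where $r_0=\infty$. The set of codes, with its action of $\tG$, depends only on $k$.

For distinct codes $\bc,\bc'$, let $c_i,c_i'$ be the first entries at which they differ, where an entry past the end of a code is taken to be $0$. The difference $c_i'-c_i$ of representatives in $\bar F$ has a well-defined class in $R$, which we denote by $c(\bc,\bc')$.

\begin{theorem}\label{thm:codes}
There is a $\tG$-equivariant bijection $\bc\mapsto\al_\bc$ from the set of codes to $X$ such that, for $\bc=(c_1,\ldots,c_n)$ and $\bc'\ne\bc$,
\[
\dim\al_\bc=d_n,\qquad\vs(\al_\bc,\al_\bc)=\vs_n,\qquad c(\al_\bc,\al_{\bc'})=c(\bc,\bc').
\]
\end{theorem}

\begin{proof}
We define the map by induction on $n$, sending the empty code to $\one$. Write $\al_i$ for the image of $(c_1,\ldots,c_i)$. We take $\al_n$ to be an element of least dimension in
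\[
Y_n=\{\be\ne\al_{n-1}:c(\al_{n-1},\be)=c_n\}.
\]
Since $\vs_{n-1}<r_n<r_{n-1}$, the representation $\al_{n-1}$ has least dimension in $B(\al_{n-1},r_n)$, so Proposition~\ref{prop:step} applies. It gives the first two formulae, and allows us to choose $\al_n$ fixed by the stabilizer of $\bc$. We make this choice for one code in each $\tG$-orbit, and extend equivariantly.

As the $r_i$ decrease, we have $\al_\bc\in Y_i$ for every $i\le n$. Proposition~\ref{prop:add}(ii), applied at the image of the longest common initial segment of $\bc$ and $\bc'$, now gives both the injectivity and the third formula.

For surjectivity, take $\ga\in X$, fixed by $\Gamma_E$ say. Starting from the empty code, and for as long as $\al_i\ne\ga$, put $c_{i+1}=c(\al_i,\ga)$. Then $r_{i+1}>\vs_i$ by Proposition~\ref{prop:add}(i), and $r_{i+1}<r_i$ because $\ga\in Y_i$ when $i\ge1$; so we obtain a code at each stage. Each $\al_i$ is fixed by $\Gamma_E$ and has dimension dividing $\dim\ga$. By~\eqref{eq:HA}, the numbers $e(E/F)(\dim\ga)^2r_i$ form a strictly decreasing sequence of positive integers, so the process stops.
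\end{proof}

\section{Computation of local constants}\label{S.eps}

Throughout this section, $E$ is a tame field and $\al,\be\in X$ are fixed by $\Gamma_E$. We choose extensions $\rho_\al,\rho_\be$ to $\Ww_E$ whose determinants have $p$-power order, with $\rho_\al=\rho_\be$ if $\al=\be$. This is possible, by twisting with tame characters, because the dimensions are powers of $p$. We put $d=\dim\al$, $\Aa=\rho_\al^\vee\otimes\rho_\al$ and $g=g_E$.

\begin{theorem}\label{thm:eps}
Let $\xi$ be a tame representation of $\Ww_E$.
\begin{enumerate}
\item If $\al$ has code $(c_1,\ldots,c_n)$, then
\[
\ep(\rho_\al^\vee\otimes\rho_\al\otimes\xi)\equiv\det\xi(C)^{-1}\ep(\xi),\qquad\text{where }C=\prod_{i=1}^nc_i^{\,d(d_i-d_{i-1})}.
\]
\item If $\al\ne\be$ and $N=\dim\al\dim\be$, then
\[
\ep(\rho_\al^\vee\otimes\rho_\be\otimes\xi)\equiv\det\xi(C)^{-1}g(C)^{N\dim\xi},\qquad\text{where }C=c(\al,\be)^N.
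\]
\end{enumerate}
In both cases $C=\cc(\al^\vee\otimes\be)$, where $\be=\al$ in~{\rm(i)}.
\end{theorem}

For odd $p$, we use Deligne's theorem~\cite{De76}: if $V$ is a virtual orthogonal Galois representation of dimension zero and trivial determinant, then $\ep(V)$ is the Stiefel--Whitney class $w_2(V)\in\{\pm1\}$. When $n$ is odd, the fundamental group of $\PGL_n(\CC)$ has odd order, so its adjoint representation lifts to the spin group. Hence
\begin{equation}\label{eq:adj}
\ep(\End S)=1,
\end{equation}
for any projective representation $S$ of odd dimension with finite image. The local constant of a self-dual representation is always a fourth root of unity, so $\ep(\Aa)\equiv1$ for every $p$.

\subsection{The diagonal case}
The representation $\Aa$ is the sum of $\one$ and a wild representation. By Lemma~\ref{lem:DH}, to prove Theorem~\ref{thm:eps}(i) we need only compute $\cc(\Aa)$, and we may suppose $d>1$. Following~\cite{PS}, we insert a Whittaker function of small support into the functional equations of~\cite{JPSS}.

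\begin{lemma}\label{lem:euler}
There is a representation $\tau$ of $\Ww_E$, of dimension $d-1$, such that $\cc(\Aa)=\cc(\rho_\al\otimes\tau)$.
\end{lemma}

\begin{proof}
Let $\pi$ be the unitary cuspidal representation of $G=\GL_d(E)$ with parameter $\rho_\al$. Its endo-class is totally wild of degree $d$, so $\pi$ is compactly induced from a group $J=B^\times J^1$. Here $B/E$ is a totally ramified extension of degree $d$, and $U^1_B\subset J^1\subset U^1(\fa)$, where $\fa$ is the hereditary order normalized by $B^\times$~\cite{BK}.

Let $U$ be the upper triangular unipotent subgroup of $G$. It fixes the row vector $e=(0,\ldots,0,1)$ and the column vector $e^*=(1,0,\ldots,0)^{\mathrm T}$. After conjugating $J$, there is a non-zero Whittaker function $W$ of $\pi$ supported on $UJ$~\cite{BH98}.

Let $(\Lambda_i)$ be the chain of $\oo_B$-lattices of row vectors, numbered so that $e\in\Lambda_0\setminus\Lambda_1$. The columns $y$ with $\Lambda_1y\subset\pp_E$ form a lattice $\oo_By_0$, where we can take $ey_0=1$. Conjugating $J$ by an element of $U$, and translating $W$, we arrange that $y_0=(0,\ldots,0,1)^{\mathrm T}$.

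The group $J/J^1=B^\times/U^1_B$ acts simply transitively on the non-zero elements of the quotients $\Lambda_i/\Lambda_{i+1}$, and likewise for columns. Since $\det J^1\subset U_E^1$, we have the following for $x\in UJ$.
\begin{itemize}
\item If $ex\in e+\Lambda_1$, then $\det x\in U^1_E$.
\item If $x^{-1}e^*=by_0$, with $b\in B^\times$, then $\det x\in\theta\Nm_{B/E}(b)^{-1}U_E^1$, where $\theta\in E^\times$ is a constant.
\end{itemize}

Let $\chi$ be a tame character of $E^\times$. We apply the functional equation for $\chi\pi\times\pi^\vee$ to the functions $(\chi\circ\det)W$ and $\overline W$, and to the characteristic function $\phi$ of $e+\Lambda_1$. Up to a sign independent of $\chi$, it reads
\begin{multline*}
\bg(0,\Aa\otimes\chi,\psi_E)\int_{U\backslash G}|W(x)|^2\phi(ex)\chi(\det x)\,dx\\
=\int_{U\backslash G}|W(x)|^2\widehat\phi(x^{-1}e^*)\chi(\det x)|\det x|_E^{-1}\,dx,
\end{multline*}
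where the right hand side is defined by analytic continuation in $\chi$.

The invariant inner product on the Whittaker model is given by integration over the mirabolic subgroup. Hence the image of the measure $|W(x)|^2|\det x|_E\,dx$ under $x\mapsto ex$ is an additive Haar measure. Applying this to $\pi^\vee$, the same holds for the image of $|W(x)|^2|\det x|_E^{-1}dx$ under $x\mapsto x^{-1}e^*$. The integral on the left is thus a positive constant. The one on the right is a constant multiple of
\[
\chi(\theta)\int_{\oo_B}\psi_E(eby_0)\chi(\Nm_{B/E}b)^{-1}db\ =\ \chi(\theta)\int_{\oo_E}\psi_E(a)\chi(a)^{-1}da .
\]
For this equality, note that $\Nm_{B/E}$ is a bijection $B^\times/U_B^1\to E^\times/U_E^1$ which preserves volumes. It induces the $d$-th power map on the residue field, so $\psi_E(eby_0)=\psi_E(\Nm_{B/E}b)$. By Tate's functional equation, the last integral is a constant multiple of $\bg(0,\chi,\psi_E)$. Comparing with Lemma~\ref{lem:DH}, we find that $\cc(\Aa)=\theta^{-1}$.

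Next, the function $h\mapsto W(\diag(h,1))$ on $\GL_{d-1}(E)$ is non-zero. By~\cite[Lemme~3.2]{JPSS0}, its zeta integral against some Whittaker function of some irreducible generic representation $\pi_1$ is non-zero. Twisting $\pi$ by $\chi$ does not change this integral, because $e\diag(h,1)=e$. The dual integral involves the values of $W$ at the elements $x=w\diag(h,1)$, where $w$ is the antidiagonal permutation matrix. These satisfy $x^{-1}e^*=y_0$, so the dual integral is multiplied by $\chi(\theta)$.

Let $\tau$ be the representation of $\Ww_E$ attached to $\pi_1$. Then $\rho_\al\otimes\tau$ is wild, because $\dim\tau<d$, and we conclude that $\cc(\rho_\al\otimes\tau)=\theta^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eps}{\rm(i)}]
We use the notation $\al_i,Y_i$ from the proof of Theorem~\ref{thm:codes}. Write $\tau^\vee|_\Pp=\bigoplus_j\ga_j$, with $\ga_j\in X$, so that
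\begin{equation}\label{eq:euler}
\cc(\Aa)=\prod_jc(\ga_j,\al)^{d\dim\ga_j}.
\end{equation}
Let $m_i$ be the sum of those $\dim\ga_j$ which are less than $d_i$. The other dimensions are divisible by $d_i$, as is $d$. Hence $d_i$ divides $m_i+1$, and $m_i\ge d_i-1$. If $\dim\ga_j<d_i$ then $\ga_j\notin Y_i$, that is, $\vs(\ga_j,\al)\ge r_i$. Putting $r_{n+1}=0$ and taking valuations in~\eqref{eq:euler}, we get
\begin{align*}
d\vs_n=\sum_j\vs(\ga_j,\al)\dim\ga_j\ &\ge\ \sum_{i=1}^nm_i(r_i-r_{i+1})\\
&\ge\ \sum_{i=1}^n(d_i-1)(r_i-r_{i+1})=\sum_{i=1}^n(d_i-d_{i-1})r_i .
\end{align*}
By~\eqref{eq:rec}, the two ends are equal. Thus $m_i=d_i-1$ for each $i$, and $\vs(\ga_j,\al)=r_i$ whenever $d_{i-1}\le\dim\ga_j<d_i$. For such a $\ga_j$, Proposition~\ref{prop:step}(i) forces $c_{r_i}(\al_{i-1},\ga_j)=0$, so that $c(\ga_j,\al)=c_i$. Substituting in~\eqref{eq:euler} gives $\cc(\Aa)=C$.
\end{proof}

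\subsection{Two lemmas}
The first lemma shows that the local constant in Theorem~\ref{thm:eps}(ii) is not affected by a small change in $\be$.

\begin{lemma}\label{lem:LC}
Let $x>0$ and let $V_1,V_2$ be representations of $\Ww_E$ of $p$-power dimension, with determinants of $p$-power order. Suppose that their restrictions to $\Ww^x$ are isomorphic, with irreducible components forming a single $\Pp$-orbit. If $\rho$ is a representation of $\Ww_E$ with $\Hom_{\Ww^x}(\rho,V_1)=0$, then $\ep(\rho^\vee\otimes V_1)\equiv\ep(\rho^\vee\otimes V_2)$.
\end{lemma}

\begin{proof}
Let $\Ww_M$ be the stabilizer in $\Ww_E$ of an irreducible component $T$ of $V_1|_{\Ww^x}$. Then $M/E$ is totally wild and $V_i=\Ind_{M/E}V_i^0$, where $V_i^0$ is the $T$-isotypic subspace. The character $\det V_1^0/\det V_2^0$ has $p$-power order on $E^\times$, hence also on $M^\times$.

Write $V_i^0=T\otimes S_i$, a tensor product of projective representations of $\Ww_M$, with $\dim S_i=n$. Put $U_i=S_1^\vee\otimes S_i$; this is a genuine representation of $\Ww_M$, trivial on $\Ww^x$. Permuting the tensor factors gives
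\[
V_1^0\otimes U_2\simeq V_2^0\otimes U_1 .
\]
As $\det U_1=1$, we see that $\det U_2$ has $p$-power order. Tensoring with $\rho^\vee$ and applying Lemma~\ref{lem:DH} over $M$, we get $\ep(\rho^\vee\otimes V_1^0)^{n^2}\equiv\ep(\rho^\vee\otimes V_2^0)^{n^2}$. Since $n$ is a power of $p$, the result follows on inducing to $\Ww_E$.
\end{proof}

For $p$ odd and $a\in E^\times$, we write $\eta_a$ for the tame quadratic character $(a,\cdot)$.

\begin{lemma}\label{lem:ind}
Suppose $p$ is odd. Let $L/E$ be totally wild, of degree $f$ and discriminant $\Delta$, so that $\det\Ind_{L/E}\one=\eta_\Delta$.
\begin{enumerate}
\item We have $\lambda_{L/E}\equiv(g(1)/g(\Delta))^f$.
\item If $\nu$ is a wild character of $L^\times$ of $p$-power order and $V=\eta_\Delta\otimes\Ind_{L/E}\nu$, then $\ep(V)\equiv g(\cc(V))^f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion and the norm are mutually inverse isomorphisms between the groups of square classes of $E$ and $L$. Write $L=E[z]$ and let $Q$ be the minimal polynomial of $z$. By Euler's formula, the form $\tr_{L/E}(y^2/Q'(z))$ has Witt index $(f-1)/2$. Since $Q'(z)\in E^\times L^{\times2}$, so has the form $\tr_{L/E}(y^2)$. It is therefore isometric to the diagonal form $\langle\Delta,\ldots,\Delta\rangle$, which has the same dimension, discriminant and Witt index. Thus
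\[
g_L(a)=g(\Delta a)^f,\qquad\text{for }a\in E^\times.
\]

Take a sufficiently ramified character $\chi$ of $E^\times$ of $p$-power order, and put $a=c(\chi)$. We compute $\ep(\chi\otimes\Ind_{L/E}\one)$ by~\eqref{eq:char} over $L$, and by Lemma~\ref{lem:DH} over $E$. This gives $\lambda_{L/E}\,g(\Delta a)^f\equiv(\Delta,a)g(a)^f$, which is~(i) by~\eqref{eq:weil}.

In~(ii), put $y=\cc(V)=\Nm_{L/E}c(\nu)$. Then
\[
\ep(V)\equiv(\Delta,y)\,\lambda_{L/E}\,g_L(c(\nu))\equiv\bigl((\Delta,y)g(1)g(\Delta y)/g(\Delta)\bigr)^f=g(y)^f.\qedhere
\]
\end{proof}

\subsection{Distinct representations}
We now prove Theorem~\ref{thm:eps}(ii). By Lemma~\ref{lem:DH}, we may suppose $\xi=\one$. The idea is to replace $\rho_\be$ by $\rho_\al\otimes V$, for a suitable monomial representation $V$.

We use the notation of the proof of Proposition~\ref{prop:add}, with $x=\delta(\al,\be)$. The group $A$ and the non-zero coset $t(\al,\be)$ are Galois stable. Let $Z\subset\Ww^x$ be the common kernel of the elements of $A$. The coset defines a non-trivial Galois invariant character $\nu$ of $Z$, of order $p$.

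The tame quotient of the absolute Galois group of $E$ has cohomological $p$-dimension one, so $\Pp$ has a closed complement $H$ in this Galois group. We extend $\nu$ to $ZH$, trivially on $H$. We then extend it, still with order $p$, to an open subgroup which contains $ZH$ and meets $\Ww^x$ in $Z$. Let $L$ be the fixed field of this subgroup; it is totally wild over $E$, of degree $f$ say.

For $p$ odd, define $V$ as in Lemma~\ref{lem:ind}(ii); for $p=2$, put $V=\Ind_{L/E}\nu$. Then $\det V$ has $p$-power order, and $V|_{\Ww^x}$ is a sum of characters from $t(\al,\be)$. Hence $\rho_\al\otimes V$ and $\rho_\be$ are proportional on $\Ww^x$. Applying Lemma~\ref{lem:LC} to suitable multiples of them gives
\begin{equation}\label{eq:replace}
\ep(\rho_\al^\vee\otimes\rho_\be)^{df}\equiv\ep(\Aa\otimes V)^{\dim\be}.
\end{equation}
For the same reason, $\cc(\Aa\otimes V)=c(\al,\be)^{d^2f}$.

Write $\Aa=\Aa_0\oplus\Aa_1$, where $\Aa_0$ is the space of $\Ww^{x+}$-fixed vectors; both summands are orthogonal. Put $m=\dim\Aa_0$ and $y=\cc(V)$. All breaks of $\Aa_1$ are greater than that of $V$. On the other hand, $Z$ is a ramification subgroup of $\Ww_L$, on which $\Aa_0$ is trivial and $\nu$ is not. We can thus apply Lemma~\ref{lem:DH} over $E$ to $\Aa_1\otimes V$, and over $L$ to the representation inducing $\Aa_0\otimes V$. This gives
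\begin{equation}\label{eq:split}
\ep(\Aa\otimes V)\equiv\ep(\Aa_1)^f\det\Aa_0(y)\,\ep(V)^m,\qquad\cc(\Aa\otimes V)=\cc(\Aa_1)^fy^m .
\end{equation}
If $p=2$, each factor on the right of the first formula is a root of unity of $2$-power order, and we are done.

Suppose now that $p$ is odd. Let $\Ww_M$ be the stabilizer in $\Ww_E$ of an irreducible component of $\al|_{\Ww^{x+}}$. Then $M/E$ is totally wild, of discriminant $D$ say, and $\Aa_0=\Ind_{M/E}\End S$, where the multiplicity space $S$ has $p$-power dimension. Hence $\det\Aa_0=\det\Aa_1=\eta_D$. By~\eqref{eq:adj} and Lemma~\ref{lem:ind}(i),
\[
\ep(\Aa_1)=\ep(\Aa_0)^{-1}\equiv(g(D)/g(1))^m .
\]
Substituting in~\eqref{eq:split}, and using Lemma~\ref{lem:ind}(ii) and~\eqref{eq:weil}, we obtain
\[
\ep(\Aa\otimes V)\equiv\bigl((D,y)g(D)g(y)/g(1)\bigr)^{mf}=g(Dy)^{mf}.
\]

Write $\dim\Aa_1=d^2-m=2l$, so that $m$ is congruent to $(-1)^l$ modulo $4$. For $a\in E^\times$, Lemma~\ref{lem:DH} and Deligne's theorem give
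\[
\eta_a(\cc(\Aa_1))=w_2(\Aa_1\otimes\eta_a-\Aa_1)=(D,a)(a,a)^l=((-1)^lD,a).
\]
Thus $\cc(\Aa_1)$ lies in the square class of $(-1)^lD$. By~\eqref{eq:split}, both $\cc(\Aa\otimes V)$ and $C$ lie in that of $(-1)^lDy$. It follows from~\eqref{eq:weil} that $g(Dy)^m=g(C)$, so that
\[
\ep(\Aa\otimes V)\equiv g(C)^f=g(C)^{d^2f}.
\]
Finally, \eqref{eq:replace} gives $\ep(\rho_\al^\vee\otimes\rho_\be)\equiv g(C)^N$. This completes the proof of Theorem~\ref{thm:eps}.\qed

\section{Synthesis}\label{S.synthesis}

We now pass from $\Pp$ to the Weil group and prove Theorem~\ref{thm:A}. The first step is to choose the extensions $\rho_\al$ coherently. For conjugate-dual representations and their signs, we refer to~\cite[\S3]{GGP}.

\begin{lemma}\label{lem:bundle}
There is a smooth representation $\Rr=\bigoplus_{\al\in X}\rho_\al$ of $\Ww_F$ in which $\Pp$ acts on $\rho_\al$ by $\al$, the stabilizer of $\al$ acts on $\rho_\al$ with determinant of $p$-power order, and $\rho_\one$ is trivial. If $p$ is odd, $\Rr$ can be chosen to carry an invariant nondegenerate symmetric bilinear form.
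\end{lemma}

\begin{proof}
Take one $\al$ in each $\Gamma$-orbit, with stabilizer $\Gamma_E$, choose $\rho_\al$ as in Section~\ref{S.eps}, and form the sum of the $\Ind_{E/F}\rho_\al$.

Suppose $p$ is odd and $\al\ne\one$, so that $\al^\vee\ne\al$. If $\al^\vee$ lies in a different orbit, we use the dual representation for that orbit. Otherwise, the stabilizer of $\{\al,\al^\vee\}$ is $\Gamma_{E_0}$, with $E/E_0$ quadratic. The conjugate-dual of $\rho_\al$ is then $\rho_\al\otimes\chi$, where $\chi$ is tame of $p$-power order, hence unramified. Twisting by the square root of $\chi$ of $p$-power order, we make $\rho_\al$ conjugate-self-dual. Its dimension is odd, so its sign is that of its determinant, and this is $+1$ because the determinant has odd order. Hence $\Ind_{E/F}\rho_\al$ is orthogonal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We identify the pairs $(\Gamma,R)$ attached to $F$ and $F'$. For corresponding tame fields, this identifies the groups $E^\times/U_E^1$ and their tame reciprocity maps. The local constants of tame representations, the constants $\lambda_{E/K}$ and the functions $g_E$ are given by Gauss sums over the residue fields, so they also agree (compare~\cite{De84}). Theorem~\ref{thm:codes} identifies both $X$ and its analogue for $F'$ with the set of codes. We choose $\Rr$ and $\Rr'=\bigoplus\rho'_\al$ as in Lemma~\ref{lem:bundle}.

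Let $\si$ be a representation of $\Ww_K$, and put $M_\al(\si)=\Hom_\Pp(\rho_\al,\si)$. Then $M(\si)=\bigoplus_\al M_\al(\si)$ is an $X$-graded representation of $\Gamma_K$, and
\[
\si=\bigoplus_{\al}\rho_\al\otimes M_\al(\si).
\]
Thus $M$ is an equivalence with the category of finite-dimensional smooth $X$-graded representations of $\Gamma_K$. We define
\[
\si'=\bigoplus_\al\rho'_\al\otimes M_\al(\si).
\]
The dimension and the depth $\vs(\one,\al)$ of $\al$ are determined by its code, so~(i) is clear. The formula for the determinant of an induced representation shows that $\det\si$ differs from the determinant of $\bigoplus_\al M_\al(\si)^{\oplus\dim\al}$ by a character of $p$-power order. We therefore also have
\begin{equation}\label{eq:det}
\det\si(a)\equiv\det\si'(a),\qquad\text{for }a\in K^\times/U^1_K .
\end{equation}

For~(ii), the space $(\si^\vee\otimes\tau)^\Pp=\bigoplus_\al\Hom(M_\al(\si),M_\al(\tau))$ is the same representation of $\Gamma_K$ for the two fields, so the $L$-factors agree. Further, $\si^\vee\otimes\tau$ is the sum, over the $\Gamma_K$-orbits of pairs $(\al,\be)$, of the representations
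\[
\Ind_{E/K}\bigl(\rho_\al^\vee\otimes\rho_\be\otimes\xi\bigr),\qquad\xi=\Hom(M_\al(\si),M_\be(\tau)),
\]
where $\Gamma_E$ is the stabilizer of $(\al,\be)$ in $\Gamma_K$. Theorem~\ref{thm:eps} expresses the conductor of each summand, and its local constant up to $\equiv$, in terms of $\xi$ and the two codes. This proves~(ii).

Suppose $p$ is odd. The form on $\Rr$ identifies $M_\al(\si^\vee)$ with the dual of $M_{\al^\vee}(\si)$, so the equivalence commutes with duality. It also identifies the $\Pp$-invariant bilinear forms on $\si$ with the forms on $M(\si)$ which pair each $M_\al(\si)$ with $M_{\al^\vee}(\si)$. This identification respects symmetry, nondegeneracy and the action of $\Gamma_K$. Hence orthogonal and symplectic structures are preserved, as are the $L$-factors of $\Sym^2\si$ and $\bigwedge^2\si$. The groups $\Ww^x$, for $x>0$, have no non-trivial self-dual irreducible representations, so
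\[
\Sw(\Sym^2\si)-\Sw({\textstyle\bigwedge^2}\si)=\Sw(\si).
\]
Together with~(ii), this gives the conductors.

Finally, let $K/K_0$ be a quadratic extension of tame fields. A conjugate-orthogonal (respectively, conjugate-symplectic) structure on $\si$ is an orthogonal (respectively, symplectic) structure on $\Ind_{K/K_0}\si$ for which $\si$ is totally isotropic, so these are preserved too. The Asai representations $\As^\pm\si$ are the complements of $\Ind\Sym^2\si$ in $\Sym^2\Ind\si$ and of $\Ind\bigwedge^2\si$ in $\bigwedge^2\Ind\si$, and~(iii) follows.
\end{proof}

\section{$L$-packets and examples}\label{S.packets}

Suppose that $F,F'$ have characteristic zero and that $p$ is odd. Let $E/F$ have degree at most two, and let $G$ be the connected isometry group of a symplectic, quadratic or hermitian space over $E$. Such a space is classified by its dimension, discriminant and Hasse invariant, all of which are described by $F^\times/U_F^1$. We thus have a corresponding space over $E'$, and a corresponding group $G'$.

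We use the Langlands correspondence of~\cite{Arthur,Mok,KMSW,Mo,Ish,CZ}, completed by~\cite{AGIKMS,HD}, in the form described in~\cite[\S\S8--10]{GGP}. The irreducible representations of $G$ and its pure inner forms are parametrized by pairs $(\vphi,\chi)$. Here $\vphi$ is a semisimple representation of $\Ww_E\times\SL_2(\CC)$, self-dual or conjugate-self-dual, of prescribed dimension and sign (and determinant, when it is orthogonal). The second entry $\chi$ is a character of the component group $S_\vphi$ of the centralizer of $\vphi$ in the dual group; its restriction to the centre determines the pure inner form.

By Theorem~\ref{thm:A}(iii) and~\eqref{eq:det}, the map $\vphi\mapsto\vphi'$ is a bijection between the parameters for $G$ and for $G'$. Since it comes from an equivalence of categories which respects forms and dimensions, it identifies $S_\vphi$ with $S_{\vphi'}$. If $\pi$ has parameter $(\vphi,\chi)$, we define $\pi'$ to be the representation with parameter $(\vphi',\chi)$.

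We use here corresponding Whittaker data for the two fields; these data are described by the additive character and a square class~\cite[\S12]{GGP}. A change of datum multiplies $\chi$ by a character which is expressed through the dimensions and determinants of the summands of $\vphi$~\cite[\S10]{GGP}, \cite{Kal}. By~\eqref{eq:det}, the map $\pi\mapsto\pi'$ does not depend on the choice. We define $\tau\mapsto\tau'$ in the same way for representations of $\GL_m(E)$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(i) The map preserves $L$-packets by construction. The representation $\pi$ is tempered if and only if $\vphi(\Ww_E)$ is bounded, and is in the discrete series if and only if $\vphi$ has finite centralizer. Both conditions are preserved, since each $\rho_\al$ has finite image. By M\oe glin~\cite{Mo}, a discrete series representation is cuspidal if and only if its Jordan set has no gaps and $\chi$ is alternating. This condition involves only the decomposition of $\vphi$ and the character $\chi$, so it is preserved too.

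(ii) For any representation $V$ of $\Ww_K\times\SL_2(\CC)$, with $K$ tame, the product
\[
\bg(s,V,\psi_K)\,\bg(-s,V^\vee,\overline{\psi_K})
\]
depends only on the residue field of $K$, the dimension and conductor of $V$, and the $L$-factors of $V$ and $V^\vee$. For tempered $\tau,\pi$, and the measures attached to $\psi$, the Plancherel measure $\mu(s,\tau\otimes\pi)$ is the product of two such terms; this is part of the correspondence cited above. The first is for $\vphi_\tau\otimes\vphi^\vee$ at $s$. The second is for the symmetric square, the exterior square or an Asai representation of $\vphi_\tau$, at $2s$. By Theorem~\ref{thm:A},
\[
\mu(s,\tau\otimes\pi)=\mu(s,\tau'\otimes\pi').
\]
For cuspidal $\tau$ and $\pi$, the reducibility points of the representation induced from $\tau|\det|^s\otimes\pi$ are determined by the Jordan set of $\pi$, and by the duality, sign and dimension of the unramified twists of $\vphi_\tau$~\cite{Mo}. They are therefore the same for $\tau'$ and $\pi'$.

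For the Haar measure attached to $\psi$, the formal degree of a discrete series representation is $|S_\vphi|^{-1}|\bg(0,\Ad\circ\vphi,\psi)|$, by~\cite{ILM,BP21,BP25}. Here $\Ad\circ\vphi$ is again a symmetric square, an exterior square or an Asai representation. The absolute value depends only on its dimension, conductor and $L$-factor, so it is preserved.

(iii) Let $\pi,\pi_0$ be representations of a Gan--Gross--Prasad pair of orthogonal or unitary groups, with parameters $(\vphi,\chi)$ and $(\vphi_0,\chi_0)$. A packet is generic if and only if its adjoint $L$-factor is regular at $s=1$~\cite{GI}, and this condition is preserved.

For generic packets, the multiplicity is $1$ if $(\chi,\chi_0)$ is the distinguished character of~\cite[\S6]{GGP}, and is $0$ otherwise~\cite{Wald,MW,BP15,GI}. The values of the distinguished character are signs. Each is the product of a local constant $\ep(V\otimes V_0)$, with $V,V_0$ summands of $\vphi,\vphi_0$, and of values of $\det V$ and $\det V_0$. These values are taken at $-1$ in the orthogonal case, and at an element of trace zero in the unitary case. By Theorem~\ref{thm:A} and~\eqref{eq:det}, the signs for $F$ and for $F'$ differ by a root of unity of odd order, so they are equal.
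\end{proof}

The formulae are simple to use, even for very wild parameters.

\begin{example}
Let $p=3$, take $u\in k^\times$, and put $c_1=\varpi^{-1/6}$ and $c_2=u\varpi^{-7/54}$. From~\eqref{eq:rec},
\[
d_1=3,\quad\vs_1=\tfrac19,\qquad d_2=9,\quad\vs_2=\tfrac{10}{81},
\]
so that $(c_1)$ and $(c_1,c_2)$ are codes; let $\al,\be$ be their images in $X$. Both have stabilizer $\Gamma_K$, where $K=F(\sqrt\varpi)$, and the other elements of $\Gamma$ send them to their duals. Let $\eta$ be the quadratic character attached to $K/F$, and let $\omega$ be a tame character of $K^\times$ extending $\eta$. Then
\[
\vphi_0=\Ind_{K/F}\rho_\al\qquad\text{and}\qquad\vphi=\Ind_{K/F}(\rho_\be\otimes\omega)
\]
are irreducible. The first is orthogonal of dimension $6$ and the second is symplectic of dimension $18$, so they are parameters of cuspidal representations of $\SO_6$ and $\SO_{19}$.

We have $\Sw(\vphi)=3$ and $\Sw(\vphi\otimes\vphi)=2\cdot81\cdot(\frac{10}{81}+\frac16)=47$, whence $\Sw(\Sym^2\vphi)=25$. As $\Sym^2\vphi$ has no inertia invariants, the representations with parameter $\vphi$ have formal degree $\frac12q^{25/2}$, where $q=\#k$.

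Next, $c(\al,\be)=c_2$ and $c(\al^\vee,\be)=2c_1$. The $27$th powers of these have odd valuation in $K$, so $g_K$ is trivial on them. Since $\lambda_{K/F}^2=\eta(-1)$, Theorem~\ref{thm:eps} gives
\[
\ep(\vphi_0\otimes\vphi)=\lambda_{K/F}^{54}\,\omega\bigl((2c_1c_2)^{27}\bigr)^{-1}=\eta(-2u)=\eta(u).
\]
Thus the pure inner form which carries the Bessel model is decided by whether $u$ is a square in $k$, by the same rule for every $3$-adic field with residue field $k$.
\end{example}

\begin{remark}\label{rmk:sharp}
The root of unity $\zeta$ in Theorem~\ref{thm:A} cannot be removed. Take $p$ odd, $F=\QQ_p$ and $F'=\FF_p((t))$, and let $\chi$ be a character of $F^\times$ of large Swan conductor $n$. Up to a fourth root of unity,
\[
\ep(\chi)\,\ep(\chi^\vee\otimes\chi^2)/\ep(\chi^2)=\chi(4),
\]
and the $p$-part of the order of $\chi(4)$ grows exponentially with $n$. The corresponding expression for $F'$ is $\ep(\chi_1)\ep(\chi_2)/\ep(\chi_1\chi_2)$, where all three characters have Swan conductor $n$. It lies in the field generated by $\sqrt p$ and the values of $\chi_1,\chi_2$ on units. In that field, roots of unity of $p$-power order have order at most $pn$.

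The hypothesis on $p$ in Theorem~\ref{thm:B} is also necessary. The unitary characters of $F^\times$ which give a real reducibility point for $\SL_2(F)$ are those of order at most two. For an extension $F$ of $\QQ_2$, their number is $2^{[F:\QQ_2]+2}$, which is not determined by the residue field.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Arthur} J.~Arthur. \emph{The endoscopic classification of representations: orthogonal and symplectic groups}. Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem{AGIKMS} H.~Atobe, W.~T. Gan, A.~Ichino, T.~Kaletha, A.~M\'{\i}nguez and S.~W. Shin. Local intertwining relations and co-tempered $A$-parameters of classical groups. arXiv:2410.13504.

\bibitem{BP15} R.~Beuzart-Plessis. Endoscopie et conjecture locale raffin\'ee de Gan--Gross--Prasad pour les groupes unitaires. \emph{Compos. Math.} 151, 2015.

\bibitem{BP21} R.~Beuzart-Plessis. Plancherel formula for $\GL_n(F)\backslash\GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups. \emph{Invent. Math.} 225, 2021.

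\bibitem{BP25} R.~Beuzart-Plessis. The Hiraga--Ichino--Ikeda conjecture on formal degrees for classical groups. arXiv:2508.08470.

\bibitem{BHS} C.~Blondel, G.~Henniart and S.~Stevens. Jordan blocks of cuspidal representations of symplectic groups. \emph{Algebra Number Theory} 12, 2018.

\bibitem{BH98} C.~J. Bushnell and G.~Henniart. Supercuspidal representations of $\GL_n$: explicit Whittaker functions. \emph{J. Algebra} 209, 1998.

\bibitem{BH14} C.~J. Bushnell and G.~Henniart. To an effective local Langlands correspondence. \emph{Mem. Amer. Math. Soc.} 231, 2014.

\bibitem{BH17} C.~J. Bushnell and G.~Henniart. Higher ramification and the local Langlands correspondence. \emph{Ann. of Math. (2)} 185, 2017.

\bibitem{BHK} C.~J. Bushnell, G.~Henniart and P.~C. Kutzko. Local Rankin--Selberg convolutions for $\GL_n$: explicit conductor formula. \emph{J. Amer. Math. Soc.} 11, 1998.

\bibitem{BK} C.~J. Bushnell and P.~C. Kutzko. \emph{The admissible dual of $\GL(N)$ via compact open subgroups}. Ann. of Math. Stud. 129, 1993.

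\bibitem{CZ} R.~Chen and J.~Zou. Local Langlands correspondence for even orthogonal groups via theta lifts. \emph{Selecta Math. (N.S.)} 27, 2021.

\bibitem{De76} P.~Deligne. Les constantes locales de l'\'equation fonctionnelle de la fonction $L$ d'Artin d'une repr\'esentation orthogonale. \emph{Invent. Math.} 35, 1976.

\bibitem{De84} P.~Deligne. Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$. In \emph{Repr\'esentations des groupes r\'eductifs sur un corps local}, Hermann, 1984.

\bibitem{DH} P.~Deligne and G.~Henniart. Sur la variation, par torsion, des constantes locales d'\'equations fonctionnelles de fonctions $L$. \emph{Invent. Math.} 64, 1981.

\bibitem{GGP} W.~T. Gan, B.~H. Gross and D.~Prasad. Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups. \emph{Ast\'erisque} 346, 2012.

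\bibitem{GI} W.~T. Gan and A.~Ichino. The Gross--Prasad conjecture and local theta correspondence. \emph{Invent. Math.} 206, 2016.

\bibitem{GV} R.~Ganapathy and S.~Varma. On the local Langlands correspondence for split classical groups over local function fields. \emph{J. Inst. Math. Jussieu} 16, 2017.

\bibitem{HD} C.~Halleck-Dub\'e. The weighted fundamental lemma for non-split groups. arXiv:2611.26750.

\bibitem{HT} M.~Harris and R.~Taylor. \emph{The geometry and cohomology of some simple Shimura varieties}. Ann. of Math. Stud. 151, 2001.

\bibitem{Hei} V.~Heiermann. Sur l'espace des repr\'esentations irr\'eductibles du groupe de Galois d'un corps local. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 323, 1996.

\bibitem{H84} G.~Henniart. Galois $\ep$-factors modulo roots of unity. \emph{Invent. Math.} 78, 1984.

\bibitem{H00} G.~Henniart. Une preuve simple des conjectures de Langlands pour $\GL(n)$ sur un corps $p$-adique. \emph{Invent. Math.} 139, 2000.

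\bibitem{Howe} R.~Howe. Tamely ramified supercuspidal representations of $\GL_n$. \emph{Pacific J. Math.} 73, 1977.

\bibitem{ILM} A.~Ichino, E.~Lapid and Z.~Mao. On the formal degrees of square-integrable representations of odd special orthogonal and metaplectic groups. \emph{Duke Math. J.} 166, 2017.

\bibitem{Ish} H.~Ishimoto. The endoscopic classification of representations of non-quasi-split odd special orthogonal groups for generic parameters. \emph{Int. Math. Res. Not.}, 2024.

\bibitem{JPSS0} H.~Jacquet, I.~I. Piatetski-Shapiro and J.~Shalika. Conducteur des repr\'esentations du groupe lin\'eaire. \emph{Math. Ann.} 256, 1981.

\bibitem{JPSS} H.~Jacquet, I.~I. Piatetski-Shapiro and J.~Shalika. Rankin--Selberg convolutions. \emph{Amer. J. Math.} 105, 1983.

\bibitem{Kal} T.~Kaletha. Genericity and contragredience in the local Langlands correspondence. \emph{Algebra Number Theory} 7, 2013.

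\bibitem{KMSW} T.~Kaletha, A.~M\'{\i}nguez, S.~W. Shin and P.-J. White. Endoscopic classification of representations: inner forms of unitary groups. arXiv:1409.3731.

\bibitem{Kaz} D.~Kazhdan. Representations of groups over close local fields. \emph{J. Analyse Math.} 47, 1986.

\bibitem{KSS} R.~Kurinczuk, D.~Skodlerack and S.~Stevens. Endo-parameters for $p$-adic classical groups. \emph{Invent. Math.} 223, 2021.

\bibitem{LRS} G.~Laumon, M.~Rapoport and U.~Stuhler. $\mathcal{D}$-elliptic sheaves and the Langlands correspondence. \emph{Invent. Math.} 113, 1993.

\bibitem{LS} J.~Lust and S.~Stevens. On depth zero $L$-packets for classical groups. \emph{Proc. Lond. Math. Soc. (3)} 121, 2020.

\bibitem{ML} S.~MacLane. A construction for absolute values in polynomial rings. \emph{Trans. Amer. Math. Soc.} 40, 1936.

\bibitem{Mo} C.~M\oe glin. Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands. \emph{Contemp. Math.} 614, 2014.

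\bibitem{MW} C.~M\oe glin and J.-L. Waldspurger. La conjecture locale de Gross--Prasad pour les groupes sp\'eciaux orthogonaux: le cas g\'en\'eral. \emph{Ast\'erisque} 347, 2012.

\bibitem{Mok} C.~P. Mok. Endoscopic classification of representations of quasi-split unitary groups. \emph{Mem. Amer. Math. Soc.} 235, 2015.

\bibitem{PS} V.~Paskunas and S.~Stevens. On the realization of maximal simple types and epsilon factors of pairs. \emph{Amer. J. Math.} 130, 2008.

\bibitem{Serre} J.-P. Serre. \emph{Local fields}. Grad. Texts in Math. 67, Springer, 1979.

\bibitem{Wald} J.-L. Waldspurger. La conjecture locale de Gross--Prasad pour les repr\'esentations temp\'er\'ees des groupes sp\'eciaux orthogonaux. \emph{Ast\'erisque} 347, 2012.

\bibitem{Weil} A.~Weil. Sur certains groupes d'op\'erateurs unitaires. \emph{Acta Math.} 111, 1964.

\end{thebibliography}
\end{document}
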